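\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Deformation spaces of Schottky sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\Hy{{\mathbb H}}
\newcommand\Sph{{\mathbb S}}
\newcommand\cU{{\mathcal U}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cP{{\mathcal P}}
\newcommand\cF{{\mathcal F}}
\newcommand\Def{\operatorname{Def}}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\dist{\operatorname{dist}}
\newcommand\id{\operatorname{id}}
\newcommand\sub{\subseteq}
\newcommand\eps{\epsilon}
\newcommand\no{\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The deformation space of a Schottky set in $\Sph^n$ consists of its quasisymmetric maps onto other Schottky sets, taken modulo M\"obius transformations. We prove that for every $n\ge3$ the spaces that arise in this way are precisely the non-empty $\sigma$-compact metrizable spaces. For each $k$ there is a Schottky set that is quasisymmetrically equivalent to exactly $k$ Schottky sets, up to M\"obius transformations.

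Similar statements follow for convex subsets of hyperbolic space and for quasiconformal deformations of Kleinian groups.
\end{abstract}

\maketitle

\section{Introduction}

\no
A \emph{Schottky set} is a set $S\sub\Sph^n$ obtained by removing three or more pairwise disjoint round open balls from the unit sphere. A homeomorphism $f$ between subsets of $\Sph^n$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that, in the chordal metric,
$$|x-y|\le s|x-z|\quad\text{implies}\quad |f(x)-f(y)|\le\eta(s)|f(x)-f(z)|.$$

By a \emph{deformation} of $S$ we mean a quasisymmetric map of $S$ onto a Schottky set in $\Sph^n$. We identify two deformations if they differ by post-composition with a M\"obius transformation, and call the resulting set the \emph{deformation space} $\Def(S)$. In this space $[f_k]\to[f]$ if $g_k\circ f_k\to f$ uniformly for suitable M\"obius transformations $g_k$. The set $S$ is \emph{rigid} if $\Def(S)$ is a single point.

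Bonk, Kleiner, and Merenkov \cite{BKM} proved that Schottky sets of measure zero are rigid when $n\ge2$, and that the converse holds when $n=2$. In the plane, rigidity can only fail along continuous families: scaling the Beltrami coefficient of an equivariant extension joins every point of $\Def(S)$ to the class of the identity. For $n\ge3$ they constructed both rigid and non-rigid sets of positive measure, and doubted that rigidity has a simple characterization. Their non-rigid set with empty interior \cite[Example~7.4]{BKM}, of a type that goes back to Apanasov (see \cite{Ap}), is built from parallel slabs that can be moved apart. Like a set with interior points, it has an infinite-dimensional family of deformations.

This raises the question of how rigidity can fail in higher dimensions. Our main result determines all possible deformation spaces. For disjoint balls $B,B'\sub\Sph^n=\partial_\infty\Hy^{n+1}$, let $\delta(B,B')$ be the distance between the hyperbolic hyperplanes bounded by $\partial B$ and $\partial B'$.

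\begin{theorem}\label{T:main}
Let $n\ge3$. A topological space is homeomorphic to the deformation space of a Schottky set $S\sub\Sph^n$ if and only if it is non-empty, metrizable, and $\sigma$-compact.

Moreover, $S$ can be chosen so that it has empty interior, any two of its complementary balls satisfy $\delta(B,B')\ge1/2$, and the identity is the only quasisymmetric map of $S$ onto itself.
\end{theorem}

So $\Def(S)$ can be a finite set, a Cantor set, the rational numbers, or any manifold. The last assertion of the theorem implies that different points of $\Def(S)$ give Schottky sets that are not M\"obius equivalent.

\begin{corollary}\label{C:k}
For all $n\ge3$ and $k\ge1$ there is a Schottky set $S\sub\Sph^n$ such that the Schottky sets in $\Sph^n$ quasisymmetrically equivalent to $S$ form exactly $k$ M\"obius equivalence classes.
\end{corollary}

Theorem~\ref{T:main} is not a test for the rigidity of a given set. It does show that no such test can rely on the existence of deformations near the identity, since a non-rigid set may have none.

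One can prescribe the deformations themselves up to an arbitrarily small error. We identify $\Sph^n$ with $\R^n\cup\{\infty\}$ and put $Q=(-1,1)^n$.

\begin{theorem}\label{T:approx}
Let $n\ge3$ and $0<r<r+\eps<1$. Let $\cF$ be a set of self-maps of $\R^n$ that contains the identity and is compact in the uniform topology. Suppose that for every $F\in\cF$ the map $F-\id$ is $r$-Lipschitz and vanishes outside $\frac12Q$.

Then there are a Schottky set $S\sub\Sph^n$ and maps $F^*$, $F\in\cF$, such that $\|F^*-F\|_\infty\le\eps$, the map $F^*-\id$ is $(r+\eps)$-Lipschitz and vanishes outside $Q$, and $F\mapsto[F^*|S]$ is a homeomorphism of $\cF$ onto $\Def(S)$.
\end{theorem}

Both theorems are proved in Section~\ref{s:proof}. They have consequences in hyperbolic geometry. Let $\mathcal C_{n+1}$ be the class of closed convex sets in $\Hy^{n+1}$ with non-empty interior that are bounded by three or more disjoint hyperplanes. The \emph{quasiconformal deformation space} of a discrete group $\Gamma$ of M\"obius transformations consists of the homomorphisms into the M\"obius group of the form $\gamma\mapsto F\circ\gamma\circ F^{-1}$ with $F$ quasiconformal. These are taken up to conjugation, with the topology induced by pointwise convergence.

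\begin{theorem}\label{T:hyp}
Let $n\ge3$.
\begin{itemize}
\item[(i)] For every $k\ge1$ some quasi-isometry class in $\mathcal C_{n+1}$ consists of exactly $k$ sets, up to isometries of $\Hy^{n+1}$.
\item[(ii)] Every non-empty $\sigma$-compact metrizable space is homeomorphic to the quasiconformal deformation space of a discrete group generated by infinitely many reflections of $\Hy^{n+1}$.
\end{itemize}
\end{theorem}

The starting point of the proof is a theorem of \cite{BKM}: if $n\ge3$ and a region is filled densely enough with balls, then every deformation is M\"obius on what remains of that region. Such regions behave like the rigid parts of a mechanism. We insert infinitely many thin parts, each time changing a given family of maps slightly so that it respects them, until no other quasiconformal map does. The parts first force a competing map to be piecewise affine. They then force it to satisfy every linear relation that holds in the family, so that it is obtained from the family by applying a linear operator. Finally, conformality makes this operator a multiplicative functional, and hence a point evaluation.

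Theorem~\ref{T:main} is in the spirit of the universality theorems for linkages that begin with Kempe; see Kapovich and Millson \cite{KM}. The idea of imposing constraints in a limit by means of thin stiff inclusions is familiar from homogenization. The closest results of this kind known to us are those of Camar-Eddine and Seppecher on limits of elastic energies \cite{CS} and of Milton on materials made of bars and pivots \cite{Mi}. Our setting differs in that the parts move by M\"obius transformations, they must be dense in the sphere, and the set of motions must be found exactly. Maps that send segments to circular arcs, which appear in Section~\ref{s:affine}, were studied by Khovanskii and Timorin; see \cite{Ti}. For work on planar Schottky sets and circle domains after \cite{BKM} see \cite{Me} and the surveys \cite{Nt,NY}.

Section~\ref{s:def} reduces the problem to one about quasiconformal maps that are M\"obius on given regions. Section~\ref{s:frames} sets up the approximation scheme. Affine maps are treated in Section~\ref{s:affine}, and linear relations in Section~\ref{s:linear}. The construction is completed in Section~\ref{s:proof}, and Theorem~\ref{T:hyp} is derived in Section~\ref{s:hyp}.

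\section{Deformations of Schottky sets}\label{s:def}

\no
From now on $n\ge3$. M\"obius transformations may reverse orientation. A map is \emph{M\"obius on} a set if it agrees there with a M\"obius transformation. We use $K$-quasiconformality in the sense of \cite{Va}, and need the following standard facts (see \cite[Sects.~19--21, 35, 37]{Va} and \cite[Ch.~11]{He}).

The $K$-quasiconformal homeomorphisms of $\Sph^n$ with prescribed values at three points form a compact set in the uniform topology. A homeomorphism that is $K$-quasiconformal off finitely many round spheres is $K$-quasiconformal. Quasiconformal homeomorphisms of $\Sph^n$ and of $\R^n$ are quasisymmetric in the chordal and the Euclidean metric, respectively. Finally, M\"obius transformations $g_k$ subconverge to a M\"obius transformation if there are triples of points $\tau_k$ such that both $\tau_k$ and $g_k(\tau_k)$ converge to triples of distinct points.

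A \emph{relative Schottky set} in a region $U\sub\Sph^n$ is obtained from $U$ by removing three or more disjoint open balls whose closures lie in $U$. It is \emph{locally porous} if each of its points has a neighborhood $V$ and constants $C,s_0>0$ with the following property: for every point $y\in V$ of the set and every $s<s_0$, the ball $B(y,s)$ meets a removed ball of diameter between $s/C$ and $Cs$. We rely on two results from \cite{BKM}.

\begin{theorem}[{\cite[Prop.~5.2]{BKM}}]\label{T:ext}
Every deformation of a Schottky set is the restriction of a quasiconformal homeomorphism of $\Sph^n$.
\end{theorem}

\begin{theorem}[{\cite[Thm.~8.1]{BKM}}]\label{T:por}
If $n\ge3$, then a quasisymmetric map of a locally porous relative Schottky set onto a relative Schottky set is the restriction of a M\"obius transformation.
\end{theorem}

The first of these gives the easy half of Theorem~\ref{T:main}.

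\begin{lemma}\label{L:nec}
The space $\Def(S)$ is metrizable and $\sigma$-compact.
\end{lemma}

\begin{proof}
Call a map normalized if it sends three fixed points of $S$ to three fixed points of a great circle. The M\"obius transformations fixing the latter points form a compact group $H$ of spherical isometries. On normalized representatives the formula $\inf_{g\in H}\sup_S|g\circ f-f'|$ defines a metric on $\Def(S)$. It induces the convergence described above, by the compactness property of M\"obius transformations.

The normalized $K$-quasiconformal maps that send each complementary ball of $S$ onto a ball form a compact set. Their restrictions are deformations. By Theorem~\ref{T:ext} these sets, for $K\in\N$, cover $\Def(S)$.
\end{proof}

\begin{proposition}\label{P:fill}
Let $U_0,U_1,\dots$ be pairwise disjoint regions in $\Sph^n$. There is a Schottky set $S$ whose complementary balls form a dense subset of $\bigcup_jU_j$ and satisfy $\delta(B,B')\ge1/2$, with the following properties.
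\begin{itemize}
\item[(i)] The deformations of $S$ are precisely the restrictions of the quasiconformal homeomorphisms $G$ of $\Sph^n$ that are M\"obius on each $U_j$.
\item[(ii)] If such a map satisfies $G(S)=S$, then it is the identity on $U_0$, and it preserves a union of two balls in each $U_j$.
\end{itemize}
\end{proposition}

\begin{proof}
In this proof we use the spherical geodesic metric. If $B$ has radius $s$ and the concentric ball $3B$ misses $B'$, then
$$\delta(B,B')\ge\log\frac{\tan(3s/2)}{\tan(s/2)}\ge\log3>1.$$

We first choose \emph{special pairs} of small disjoint balls, $n+2$ pairs in $U_0$ and one in every other $U_j$. We require that their values of $\delta$ are distinct numbers in $(1/2,1)$, and that the triple of each special ball lies in its region and misses the other pairs. Each pair determines a point of $\Hy^{n+1}$, the midpoint of the common perpendicular of its two hyperplanes. By placing the pairs in $U_0$ near $n+2$ points in general position, we ensure that their midpoints do not lie in a hyperplane.

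Next we fill each $U_j$. Let $m$ run through the integers for which $10^{-m}$ is smaller than the radii of the special balls in $U_j$, in increasing order. At step $m$ we add balls $B$ of radius $10^{-m}$ one at a time, for as long as possible, so that $3B\sub U_j$ and $3B$ misses all balls chosen earlier. Let $S$ be the complement of all chosen balls. Two of them have $\delta>1$ unless they form a special pair.

Let $y\in S$ be close to a given point of $S\cap U_j$, and let $s=10^{-m}$ be small. The balls in $U_j$ of radius at least $s$ have mutual distance at least $2s$, so at most one of them meets $B(y,s)$. Since it does not contain $y$, some ball $B(z,s/2)\sub B(y,s)$ misses them all. The ball $B(z,s/10)$ could not be added at the end of step $m+1$, and so $B(y,s)$ meets a chosen ball of radius $s/10$. Hence $S\cap U_j$ is a locally porous relative Schottky set in $U_j$. In particular, the balls are dense in $U_j$.

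A map $G$ as in (i) clearly restricts to a deformation. Conversely, let $f$ be a deformation and $F$ a $K$-quasiconformal extension. Then $f(S\cap U_j)$ is a relative Schottky set in $F(U_j)$. By Theorem~\ref{T:por}, $f$ agrees on $S\cap U_j$ with a M\"obius transformation $g_j$. For a complementary ball $B\sub U_j$, the balls $g_j(B)$ and $F(B)$ have the same boundary and both miss $f(S\cap U_j)$, so they coincide. Replace $F$ by $g_j$ on these balls, one ball at a time. Each resulting map is $K$-quasiconformal, and the sequence converges uniformly since the diameters of the balls $F(B)$ tend to $0$. The limit is the required map $G$.

If $G(S)=S$, then $G$ sends each special pair to a pair of complementary balls with the same value of $\delta$, and hence to itself. The M\"obius transformation $G|U_0$ then fixes the $n+2$ midpoints, and so it is the identity.
\end{proof}

\section{Frames and enforceable conditions}\label{s:frames}

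\no
In Sections~\ref{s:frames}--\ref{s:linear} we fix a compact metric space $T$, a base point $o\in T$, a continuous function $r\colon T\to(0,1)$, and $K\ge1$. Metric notions in $\R^n$ are Euclidean, and $N_h(\cdot)$ denotes the open $h$-neighborhood.

Let $X$ be the separable Banach space of continuous maps $T\to\R^n$ that vanish at $o$, with the supremum norm. By a \emph{matrix} we usually mean a linear map $A\colon\R^n\to X$, that is, a continuous family of real matrices $A(t)$ with $A(o)=0$. It is \emph{admissible} if $\|A(t)\|<r(t)$ in the operator norm for all $t$. It is \emph{conformal} if each $I+A(t)$ is a positive multiple of a rotation. We write $\xi\otimes e$ for the matrix $x\mapsto\langle x,e\rangle\xi$.

A \emph{field} is a map $u\colon\R^n\to X$. It encodes the family of maps
$$F_t=\id+u_t,\qquad u_t(x)=u(x)(t),\qquad t\in T.$$
The field is \emph{admissible} if $\Lip(u_t)\le r(t)-c$ for some $c>0$ and all $t$. Then each $F_t$ is an orientation preserving bi-Lipschitz homeomorphism of $\R^n$. The field is \emph{piecewise affine} if it is continuous and is affine on each component of the complement of finitely many hyperplanes.

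Put $U_0=\Sph^n\setminus\bar Q$. A \emph{frame} $(u,\cU)$ consists of an admissible field $u$ and a finite collection $\cU\ni U_0$ of semialgebraic regions with pairwise disjoint closures, called \emph{bodies}, such that:
\begin{itemize}
\item[(a)] $u=0$ near $\bar U_0$, and near the closure of every other body $u$ is affine with conformal gradient;
\item[(b)] the open set $W=\Sph^n\setminus\bigcup_{U\in\cU}\bar U$ is connected, and $\bar W$ contains the boundary of each body.
\end{itemize}
A \emph{cell} is a component of the set of points in $W$ near which $u$ is affine. On each cell $u$ has a constant admissible gradient. A frame $(u',\cU')$ is an \emph{$\eps$-refinement} of $(u,\cU)$ if $\cU\sub\cU'$, $u'=u$ on the bodies in $\cU$, and $\|u'-u\|_\infty\le\eps$.

Let $\cQ(\cU)$ be the set of $K$-quasiconformal homeomorphisms of $\Sph^n$ that are the identity on $U_0$ and M\"obius on each body. With the supremum distance on $\bar Q$ this is a compact metric space. A subset $\cP\sub\cQ(\cU)$, or the condition defining it, is \emph{enforceable} for $(u,\cU)$ if for every $\eps>0$ there is an $\eps$-refinement $(u',\cU')$ with $\cQ(\cU')\sub N_\eps(\cP)$. The set $\cQ(\cU)$ itself is enforceable.

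\begin{lemma}\label{L:limit}
Let $(u^k,\cU_k)$ be $\eps_k$-refinements of $(u,\cU)$ with $\eps_k\to0$, and let $\cP_k$ be enforceable for $(u^k,\cU_k)$. If $\cP\sub\cQ(\cU)$ contains all subsequential limits of sequences $G_k\in\cP_k$, then $\cP$ is enforceable for $(u,\cU)$.
\end{lemma}

\begin{proof}
Given $\eps>0$, compactness yields $k$ with $\cP_k\sub N_{\eps/2}(\cP)$ and $\eps_k\le\eps/2$. Take an $\eps/2$-refinement $(u',\cU')$ of $(u^k,\cU_k)$ with $\cQ(\cU')\sub N_{\eps/2}(\cP_k)$.
\end{proof}

We now describe four ways of refining a frame.

\begin{lemma}\label{L:PL}
For every $\eps>0$ a frame has an $\eps$-refinement with the same bodies and a piecewise affine field.
\end{lemma}

\begin{proof}
Convolve $u$ with a radial mollifier of small support. This does not increase $\Lip(u_t)$, and the result has second derivatives bounded uniformly in $t$. Now interpolate linearly on a standard triangulation of $\R^n$ of small mesh. This changes the gradients by a uniformly small amount. Both operations preserve affine maps, so they do not change $u$ near the bodies.
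\end{proof}

\begin{lemma}\label{L:implant}
Let $p$ lie in a cell with gradient $A$, and let $B$ be an admissible matrix. There is an admissible field $u'$ that has gradient $B$ near $p$, such that $u'-u$ is piecewise affine, arbitrarily small, supported in an arbitrarily small neighborhood of $p$, and takes values in $(B-A)(\R^n)$. If $Av=Bv$ for a given $v\ne0$, we can also have $u'=u$ on the line $p+\R v$.
\end{lemma}

\begin{proof}
Use orthonormal coordinates centered at $p$, with $v$ along the first axis. Let $m(x)=\max\{1-|x|_\infty,0\}$, and let $\Psi_i(x)$ be the point of $[-m(x),m(x)]$ nearest to $x_i$. The map $\Psi=(\Psi_1,\dots,\Psi_n)$ is piecewise affine and preserves the first axis. It is the identity for $|x|_\infty\le1/2$, and it vanishes for $|x|_\infty\ge1$. Put $h_j=2^{-j}h$ and
$$u'(x)=u(x)+\frac1N(B-A)\sum_{j=0}^{N-1}h_j\Psi(x/h_j).$$
For $h_{j+1}<|x|_\infty<h_j$, $0\le j<N$, the gradient of $u'$ is $A+\frac jN(B-A)+O(1/N)$. For $|x|_\infty<h_N$ it is $B$. By convexity of the norm, $u'$ is admissible when $N$ is large. Now take $h$ small.
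\end{proof}

\begin{lemma}\label{L:log}
Let $\gamma\sub W$ be compact, and let $\ell$ be an admissible field equal to $u$ on $\gamma$. For every $h>0$ there is a function $\phi\colon\R^n\to[0,1]$, equal to $1$ near $\gamma$ and to $0$ outside $N_h(\gamma)$, such that $u'=(1-\phi)u+\phi\ell$ is admissible. We have $\|u'-u\|_\infty\le2h$.
\end{lemma}

\begin{proof}
Let $d=\dist(\cdot,\gamma)$, so that $|u_t-\ell_t|\le2d$. Let $\phi$ be the truncation of $c\log(h/d)$ to $[0,1]$. Then $|\nabla\phi|\le c/d$, and hence
$$\|Du'_t\|\le\max\{\Lip(u_t),\Lip(\ell_t)\}+2c$$
almost everywhere. It suffices to take $c>0$ small.
\end{proof}

Let $\gamma\sub W$ be a point, a segment, or a union of two segments with a common endpoint. We call $\gamma$ a \emph{rod} if $u$ agrees on $\gamma$ with an affine field whose gradient is admissible and conformal.

Every segment in $W$ on which $u$ is affine is a rod. Indeed, let $v$ be its unit direction and $\xi\in X$ the derivative of $u$ along it. Let $I+M(t)$ be $|v+\xi(t)|$ times the rotation that turns $v$ into the direction of $v+\xi(t)$ and fixes all vectors orthogonal to both. This is continuous in $t$, since $|\xi(t)|<1$, and $Mv=\xi$. On the plane of the rotation $M(t)$ is multiplication by a complex number $z-1$ of modulus $|\xi(t)|$. On the orthogonal complement it is multiplication by $|z|-1$. So $\|M(t)\|=|\xi(t)|<r(t)$.

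\begin{lemma}\label{L:rod}
Given finitely many pairwise disjoint rods and $\eps>0$, there is an $\eps$-refinement in which each rod lies in a body and the field is unchanged on the rods.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:log} to each rod $\gamma$ and its affine field, with $h$ so small that the sets $N_h(\gamma)$ have disjoint closures in $W$. Add the body $N_{h'}(\gamma)$, where $h'$ is so small that $\phi=1$ near its closure. Since $\gamma$ is star-shaped about one of its points, every ray from that point meets each positive level set of $d=\dist(\cdot,\gamma)$ exactly once. Hence the shell $\{h'<d<h\}$ is connected, and condition (b) persists.
\end{proof}

We will often use general position. Since $n\ge3$, two finite unions of segments become disjoint after an arbitrarily small translation of one of them. Likewise, by moving its vertices slightly, one can turn a polygonal path into an arc that avoids finitely many given segments.

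\section{Affine maps}\label{s:affine}

\no
Thin bodies can force a map to be M\"obius on all segments in a cell. Such a map need not be affine: projective maps have this property too. We measure the difference as follows. If $G$ agrees with a M\"obius transformation $g$ on a non-degenerate segment $\sigma$, we call $g(\infty)$ the \emph{pole} of $\sigma$ (for $G$).

The pole is well defined, since the restriction of $g$ to a line is determined by three values. In fact, let $s$ be an affine parameter on the line, suppose $g(s_1)\ne\infty$, and let $\iota(y)=y/|y|^2$. Then
\begin{equation}\label{E:three}
\iota\big(g(s)-g(s_1)\big)\ \text{ is an affine function of }\ 1/(s-s_1),
\end{equation}
because a M\"obius transformation that fixes $\infty$ is affine. The pole is $\infty$ if and only if $G$ is affine on $\sigma$. Suppose $G_k\to G$ in $\cQ(\cU)$ and $G_k$ is M\"obius on segments $\sigma_k\to\sigma$. Then $G$ is M\"obius on $\sigma$ and the poles converge, by the compactness property of M\"obius transformations.

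\begin{lemma}\label{L:pole}
Suppose $G\in\cQ(\cU)$ is M\"obius on every segment in a region $\Omega\sub Q$.
\begin{itemize}
\item[(i)] All segments in $\Omega$ of a given direction $v$ have the same pole $P_\Omega(v)$.
\item[(ii)] If $P_\Omega(v_1)=P_\Omega(v_2)=\infty$, then $P_\Omega(v)=\infty$ for all $v\ne0$ in the span of $v_1$ and $v_2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By connectedness it suffices to consider segments in a planar parallelogram in $\Omega$, with affine coordinates $(x,y)$. The map $G$ is a rational function of $y$ on three fixed segments $x=s_1,s_2,s_3$. Applying \eqref{E:three} on the segments $y=\text{const}$, we see that $G$ is a rational function of $(x,y)$. Regard it as a map into $\Sph^n\sub\R\mathrm P^{n+1}$, and represent it by homogeneous polynomials in three variables without a common factor. These have only finitely many common zeros in $\R\mathrm P^2$. If the point at infinity of a line is not one of them, then the value of the rational map at this point is the pole of the line. So parallel segments have the same pole, except possibly in finitely many directions. By continuity of the pole there are no exceptions.

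(ii) Near a point $p\in\Omega$ the map $G(p+xv_1+yv_2)$ is affine in $x$ and in $y$ separately, and hence a polynomial. A M\"obius transformation that is a polynomial on a segment fixes $\infty$.
\end{proof}

\begin{lemma}\label{L:taut}
Let $\sigma_1,\dots,\sigma_m\sub W$ be pairwise disjoint segments on each of which $u$ is affine. The following condition is enforceable: $G$ is M\"obius on each $\sigma_i$ and on each segment contained in a cell, and $P_\Omega$ is constant for each cell $\Omega$ with conformal gradient.
\end{lemma}

\begin{proof}
Consider all segments in cells, and all unions of two segments with a common endpoint in cells with conformal gradient. These are rods. Choose a sequence of them that is dense among the rods of each of the two kinds. For $k\in\N$, translate the first $k$ within their cells by less than $1/k$, so that they miss each other and the $\sigma_i$. Put them and the $\sigma_i$ into bodies by Lemma~\ref{L:rod}, obtaining a $1/k$-refinement $(u^k,\cU_k)$.

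A limit of maps in $\cQ(\cU_k)$ is M\"obius on each $\sigma_i$ and on all the rods considered. If it is M\"obius on the union of two segments, then these have the same pole. Now apply Lemma~\ref{L:limit}.
\end{proof}

We want to show that all poles can be forced to be $\infty$. The two preceding lemmas let us pass this property from some directions to others. To keep track of this, we call a pair $(v,\xi)\in(\R^n\setminus\{0\})\times X$ \emph{derivable} if it is obtained by finitely many uses of the following rules.
\begin{itemize}
\item[(R1)] Every pair $(v,0)$ is derivable.
\item[(R2)] If $B$ is admissible and conformal and $(v_1,Bv_1)$ is derivable, then so is $(v,Bv)$ for all $v\ne0$.
\item[(R3)] If $B$ is admissible and $(v_1,Bv_1)$, $(v_2,Bv_2)$ are derivable, then so is $(v,Bv)$ for all $v\ne0$ in the span of $v_1$ and $v_2$.
\end{itemize}

\begin{lemma}\label{L:derive}
The pair $(v,Av)$ is derivable for every admissible matrix $A$ and every $v\ne0$.
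\end{lemma}

\begin{proof}
Non-zero multiples of derivable pairs are derivable. Let $e_1,\dots,e_n$ be any orthonormal basis. Let $\zeta\in X$ be small in terms of $n$ and $\min r$, and put $y=e_1+\zeta$.

Suppose first that $|y(t)|=1$ for all $t$. The Gram--Schmidt process gives a unit vector $y'(t)$ close to $e_2$ and orthogonal to $y(t)$ and $e_3$. It also gives rotations $R_1(t),R_2(t)$ close to $I$ with
$$R_1e_3=e_3,\qquad R_1e_2=y'=R_2e_2,\qquad R_2e_1=y.$$
These are continuous in $t$ and equal to $I$ at $o$. Starting from $(e_3,0)$, we apply (R2) with $R_1-I$ and then with $R_2-I$, and derive $(e_1,\zeta)$.

For general small $\zeta$, choose a continuous $z(t)$ close to $e_2$ with $z\perp y$, $|z|^2=2-|y|^2$, and $z(o)=e_2$. Let $Be_1=\zeta$, $Be_2=z-e_2$, and $Be_i=0$ for $i\ge3$. Then $I+B$ sends the vectors $v_\pm=(e_1\pm e_2)/\sqrt2$ to unit vectors. So $(v_\pm,Bv_\pm)$ are derivable by the first case, and (R3) gives $(e_1,\zeta)$.

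Finally, let $v=e_1$ and $B=(Ae_1)\otimes e_1$. This matrix is admissible, and $Be_2=0$. If $w\ne e_2$ is a unit vector in the span of $e_1,e_2$ close enough to $e_2$, then $Bw$ is small, and so $(w,Bw)$ is derivable. Now (R3) gives $(e_1,Ae_1)$.
\end{proof}

\begin{proposition}\label{P:affine}
If $u$ is piecewise affine, then the condition that $G$ is affine on every cell is enforceable.
\end{proposition}

\begin{proof}
A map is affine on a cell if it is affine on all segments in it. Using a dense sequence of segments and Lemma~\ref{L:limit} as before, we only need to enforce that $G$ is affine on finitely many given pairwise disjoint segments in cells. Call these segments \emph{marked}. We make three arbitrarily small changes to $u$.

\smallskip\no\emph{Step 1.}
Let $\sigma$ be a marked segment of direction $v$ in a cell with gradient $A$, and fix a derivation of $(v,Av)$. Its last step involves a matrix $B$ with $Bv=Av$ and at most two earlier pairs $(v_i,Bv_i)$. For (R1) we take $B=0$ and call $\sigma$ \emph{terminal}. By Lemma~\ref{L:implant} we change $u$ near the midpoint of $\sigma$, but not on $\sigma$, so that it has gradient $B$ on an open ball $D_\sigma$ about the midpoint.

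If $\sigma$ is not terminal, we mark disjoint segments of directions $v_i$ in $D_\sigma\setminus\sigma$, the \emph{successors} of $\sigma$. We join an endpoint of each of them to the midpoint of $\sigma$ by a polygonal arc in $D_\sigma$ that avoids their midpoints. These arcs are the \emph{links} of $\sigma$. We treat the successors in the same way, using the corresponding parts of the derivation. Each change is made in a neighborhood so small that it misses all links, all other marked segments, and all balls $D_{\sigma'}$ with $\sigma'$ terminal that have been chosen so far.

The process ends after finitely many steps. The field is still piecewise affine, the marked segments are pairwise disjoint, and $u$ is affine on each of them.

\smallskip\no\emph{Step 2.}
Let $C=Q\cap N_c(\partial Q)$, with $c$ so small that $C\sub W$ and $u=0$ near $\bar C$. For each terminal $\sigma$ choose a polygonal arc in $W$ from $D_\sigma$ to $C$. By general position these arcs are pairwise disjoint, avoid all marked segments and links, and have their vertices in cells. By Lemma~\ref{L:implant} we make $u$ constant near each vertex, working away from the marked segments and links. Nothing has to be changed in cells with gradient $0$.

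For each vertex choose a region $D\sub W$ containing it such that $u$ is constant near $\bar D$. For the first vertex we take a ball that also contains the midpoint of $\sigma$, and for the last vertex we take $C$. Shorten the edges slightly, so that they become pairwise disjoint segments $\tau$ with endpoints in these regions $D$.

\smallskip\no\emph{Step 3.}
Let $\pi$ be the nearest point projection onto such a segment $\tau$. It is $1$-Lipschitz, so $u\circ\pi$ is admissible. Apply Lemma~\ref{L:log} to $\tau$ and $\ell=u\circ\pi$. For small $h$ these changes take place in disjoint sets that miss the marked segments and links. They do not alter $u$ on the regions $D$, since $u\circ\pi=u$ on $D\cap N_h(\tau)$. As $u|\tau$ is piecewise affine, a thin neighborhood of $\tau$ is now cut by finitely many hyperplanes orthogonal to $\tau$ into convex pieces on which the field is affine.

\smallskip
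Apply Lemma~\ref{L:taut} to the resulting frame and all marked segments, and let $G$ satisfy its conclusion. By Lemma~\ref{L:limit} it remains to show that every marked segment has pole $\infty$.

In each region $D$ all segments have the same pole, because the gradient $0$ is conformal. For $D=C$ this pole is $\infty$, since segments in $C$ converge to segments in $\partial Q$, where $G$ is the identity. Now let $w$ be orthogonal to one of the segments $\tau$. Two adjacent pieces along $\tau$ have the same pole in the direction $w$, namely the pole of a segment in their common face. So the regions $D$ at the two ends of $\tau$ have the same pole. Going along the arcs, we find that all terminal segments have pole $\infty$.

Suppose the successors of $\sigma$ have pole $\infty$. The links of $\sigma$ lie in a single cell $\Omega$ with gradient $B$, and $\Omega$ contains a subsegment of $\sigma$ and of each successor. Thus $P_\Omega(v_i)=\infty$. It follows that $P_\Omega(v)=\infty$, by Lemma~\ref{L:taut} in the case of (R2) and by Lemma~\ref{L:pole}(ii) in the case of (R3). So $\sigma$ has pole $\infty$, and the claim follows by induction.
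\end{proof}

\section{Linear relations}\label{s:linear}

\no
The next proposition ties together the behavior of $G$ in different cells.

\begin{proposition}\label{P:linear}
If $u$ is piecewise affine, then the following condition is enforceable: there is a linear map $\chi\colon X\to\R^n$ such that $G=\id+\chi\circ u$ on $W$.
\end{proposition}

\begin{proof}
Fix finitely many hyperplanes off which $u$ is locally affine. Let $W_0$ and $W_1$ be the sets of points of $W$ that lie on none and on exactly one of them, respectively. The set $W_0\cup W_1$ is connected. The semialgebraic set $W_1$ has finitely many components; pick points $p_1,\dots,p_m$, one in each.

Let $p\in W_1$, and let $\lambda$ be an affine function with $|\nabla\lambda|=1$ that vanishes on the hyperplane through $p$. Suppose a continuous map $g$ agrees near $p$ with affine maps $g_\pm$ on the two sides $\{\pm\lambda>0\}$. We define its \emph{jump} $J_p(g)$ by $g_+-g_-=J_p(g)\lambda$. It does not depend on the sign of $\lambda$, and it is locally constant in $p$.

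We will enforce that $g=G-\id$ is locally affine on $W_0$ and that, for real $c_j$,
\begin{equation}\label{E:rel}
\sum_jc_jJ_{p_j}(u)=0\quad\text{implies}\quad\sum_jc_jJ_{p_j}(g)=0.
\end{equation}
This suffices. Indeed, there is then a linear map $\chi$ with $\chi(J_{p_j}(u))=J_{p_j}(g)$ for all $j$. The map $g-\chi\circ u$ has no jumps, so it is affine on $W$. It tends to $0$ at $\partial Q$, so it vanishes.

\smallskip\no\emph{The tubes.}
Choose a basis of the space of relations on the left of \eqref{E:rel}. For each basis element choose a polygonal arc $\Gamma\sub W_0\cup W_1$ with vertices in $W_0$ that meets every component of $W_1$. By general position we can take these arcs pairwise disjoint. We describe the construction for one of them.

Let $q_1,\dots,q_N$ be the points of $\Gamma\cap W_1$ in their order along $\Gamma$. Let $\lambda_i$ be the function $\lambda$ at $q_i$ that increases along $\Gamma$. After renumbering the coefficients and inserting zeros, the relation reads $\sum_ic_iJ_{q_i}(u)=0$. Put
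$$b_i=\sum_{j\le i}c_jJ_{q_j}(u)\in X,\qquad\text{so that}\quad b_0=b_N=0.$$
Let $a_0,\dots,a_N$ be the affine fields that agree with $u$ near the successive components of $\Gamma\setminus W_1$. Then $a_i-a_{i-1}=J_{q_i}(u)\lambda_i$.

For each edge $e$ of $\Gamma$ choose an affine map $\Pi_e\colon\R^n\to\R^{n-1}$ that vanishes on $e$ and is isometric on the hyperplanes orthogonal to $e$. For consecutive edges we require $\Pi_{e'}=\Pi_e\circ R$, where $R$ is the reflection that interchanges the two rays at the common vertex. Cut off the prism $\{|\Pi_e|_\infty<2h\}$ by the mirrors of these reflections, and at the ends of $\Gamma$ by hyperplanes orthogonal to the edge. For small $h$ the prisms fit together to an embedded tube $Z\sub W$, and the tubes of different arcs are disjoint. The functions $|\Pi_e|_\infty$ combine to a continuous function $\rho$ on $Z$. Put
$$\theta=\max\{h-\rho,0\}.$$
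The part $\{\rho\le h\}$ of each prism consists of $2(n-1)$ convex \emph{sectors}. Each of them contains the edge, and $\theta$ is affine on it.

Fix $\kappa>0$. In the prism through $q_i$ the surface $\{\lambda_i+\kappa c_i\theta=0\}$ meets each line parallel to the edge once, within $O(h)$ of $q_i$. These surfaces cut $Z$ into successive parts $Z_0,\dots,Z_N$. Define
$$u^h=a_i+\kappa\theta b_i\quad\text{on }Z_i,$$
and $u^h=u$ outside the tubes. The formulas on $Z_i$ and $Z_{i-1}$ differ by $J_{q_i}(u)(\lambda_i+\kappa c_i\theta)$, which vanishes on the interface. Where $\theta=0$ we have $u^h=u$. So $u^h$ is continuous and piecewise affine, and $u^h\to u$ uniformly as $h\to0$. Its gradients are within $\kappa\max_i\|b_i\|$ of gradients of $u$. We choose $\kappa$, independently of $h$, so that $u^h$ is admissible.

\smallskip\no\emph{The relation.}
By Proposition~\ref{P:affine} we can enforce for $(u^h,\cU)$ that $g=G-\id$ is affine on every cell. Consider such a map. The outer part $Z_i\cap\{\rho>h\}$ is connected because $n\ge3$, so $g$ agrees there with an affine map $g_i$. We have $g_i-g_{i-1}=J_i\lambda_i$, where $J_i$ is the jump of $g$ between these outer parts.

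On the intersection of a sector with $Z_i$, the map $g-g_i$ is affine and vanishes on the face $\{\theta=0\}$. Hence it equals $\theta\beta$ for some $\beta\in\R^n$. Since $\theta=h$ on $\Gamma$, continuity shows that $\beta$ is the same vector $\beta_i$ for all sectors in $Z_i$. We have $\beta_0=\beta_N=0$, because $u^h$ is affine on all of $Z_0$ and of $Z_N$. At the point where $\Gamma$ passes from $Z_{i-1}$ to $Z_i$ we have $\theta=h$ and $\lambda_i=-\kappa c_ih$. Continuity of $g$ at this point gives $\beta_i-\beta_{i-1}=\kappa c_iJ_i$. Summing over $i$, we obtain
$$\sum_ic_iJ_i=0.$$

Fix a point $q_i'\ne q_i$ of $W_1$ close to $q_i$. For small $h$ we have $J_i=J_{q_i'}(g)$, since a small disk about $q_i$ in $W_1$ stays connected when the convex section of $\{\rho\le h\}$ is removed. Now let $g$ be a limit of such maps as $h\to0$. It is locally affine on $W_0$ off the arcs. As arcs do not locally separate $\R^n$, it is locally affine on $W_0$. The jumps at the points $q_i'$ converge, and so \eqref{E:rel} holds. Lemma~\ref{L:limit} completes the proof.
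\end{proof}

For a matrix $A$ we write $\chi(A)$ for the real matrix $\chi\circ A$.

\begin{lemma}\label{L:char}
Let $\chi\colon X\to\R^n$ be a bounded linear map. Suppose that $I+\chi(M)$ is a scalar multiple of an orthogonal matrix whenever $M$ is admissible and conformal. Then there is $t\in T$ such that $\chi(\xi)=\xi(t)$ for all $\xi\in X$.
\end{lemma}

\begin{proof}
For a continuous function $\psi\colon T\to\R$ with $\psi(o)=0$, define a real matrix $\mu(\psi)$ by $\mu(\psi)v=\chi(\psi v)$. If $Y$ is the identity or a real skew-symmetric matrix, then $M=\exp(s\psi Y)-I$ is admissible and conformal for small $s$. Differentiating the hypothesis at $s=0$ shows that the symmetric part of $\mu(\psi)Y$ is scalar. In particular, the diagonal entries of $\mu(\psi)Y$ are all equal.

Let $Y_{ij}$ send $e_i$ to $e_j$, $e_j$ to $-e_i$, and the other basis vectors to $0$. Since $n\ge3$, one diagonal entry of $\mu(\psi)Y_{ij}$ is zero, while the $i$-th is $\langle\mu(\psi)e_j,e_i\rangle$. So $\mu(\psi)$ is diagonal. Taking $Y=I$ we see that it is scalar, and we regard $\mu$ as a linear functional.

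Now take $Y=Y_{12}$. Then $I+\chi(M)$ fixes $e_3$, so it sends $e_1$ to a unit vector. This means that
$$\big(1+\mu(\cos(s\psi)-1)\big)^2+\mu(\sin(s\psi))^2=1.$$
The terms of order $s^2$ give $\mu(\psi^2)=\mu(\psi)^2$. By polarization $\mu$ is multiplicative. Setting $\mu(1)=1$ extends it to an algebra homomorphism $C(T)\to\R$, and every such homomorphism is evaluation at a point.
\end{proof}

\begin{proposition}\label{P:key}
For every frame $(u,\cU)$ the condition that $G=\id+u_t$ for some $t\in T$ is enforceable.
\end{proposition}

\begin{proof}
Let $M_1,M_2,\dots$ be dense in the set of admissible conformal matrices, and let $c=\frac12\min r$. For each $k$ we construct a $1/k$-refinement $(u^k,\cU_k)$.

First make the field piecewise affine by Lemma~\ref{L:PL}. Let $E_k\sub X$ be a finite-dimensional subspace containing its values and the ranges of $M_1,\dots,M_k$. Choose a finite $c/2$-dense subset $\Xi_k$ of the sphere of radius $c$ in $E_k$. By Lemma~\ref{L:implant} we create disjoint balls in $W$ on which the gradients are $M_1,\dots,M_k$ and $\xi\otimes e_1$, $\xi\in\Xi_k$. The resulting field $u^k$ is piecewise affine with values in $E_k$. Inside each ball with gradient $M_j$ we add a smaller ball of radius less than $1/k$ as a body. Let $W_k$ be what remains of $W$.

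By Proposition~\ref{P:linear} we can enforce that $G=\id+\chi_k\circ u^k$ on $W_k$ for a linear map $\chi_k\colon E_k\to\R^n$. Let $G_k\in\cQ(\cU_k)$ be such a map. Just outside the $j$-th new body it is affine with linear part $I+\chi_k(M_j)$. It is M\"obius on the body, so this affine map takes a round sphere to a round sphere. Hence $I+\chi_k(M_j)$ is a multiple of an orthogonal matrix for $j\le k$.

For $\xi\in\Xi_k$ the linear map $I+\chi_k(\xi)\otimes e_1$ is $K$-quasiconformal and fixes $e_2$. So $|\chi_k(\xi)|\le C$, where $C$ depends only on $n$ and $K$. It follows that $c\|\chi_k\|\le C+c\|\chi_k\|/2$, that is, $\|\chi_k\|\le2C/c$. By the Hahn--Banach theorem we extend the maps $\chi_k$ to $X$ with uniformly bounded norms.

Suppose that $G_k\to G$ along a subsequence. Since $X$ is separable, we may assume that $\chi_k\to\chi$ pointwise. Every point of $W$ is a limit of points of $W_k$, and so $G=\id+\chi\circ u$ on $W$. By density of the $M_j$, the map $\chi$ satisfies the hypothesis of Lemma~\ref{L:char}. Thus $G=\id+u_t$ on $\bar W$ for some $t$.

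On a body $U$, both $G$ and $\id+u_t$ are given by orientation preserving M\"obius transformations, and these agree on $\partial U$. They coincide, because $\partial U$ separates $\Sph^n$, whereas the fixed point set of a non-trivial orientation preserving M\"obius transformation does not. So $G=\id+u_t$ everywhere, and Lemma~\ref{L:limit} applies.
\end{proof}

\section{Schottky sets with prescribed deformations}\label{s:proof}

\no
Theorems~\ref{T:main} and~\ref{T:approx} both follow from the next statement.

\begin{proposition}\label{P:final}
Let $(T,o)$ be a pointed compact metric space, and let $\eps>0$. Let $u^0$ be a field with compact support in $Q$ that is admissible for a constant $r_0\in(0,1)$. Let $q_k\colon T\to(0,1]$, $k\ge1$, be continuous functions with $q_k(o)=1$, and put
$$q=\inf_kq_k,\qquad T'=\{t\in T:q(t)>0\}.$$
Then there is a field $u$ that vanishes outside $Q$ and satisfies
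\begin{equation}\label{E:lip}
\|u-u^0\|_\infty\le\eps,\qquad\Lip(u_t)\le1-(1-r_0)q(t),
\end{equation}
and there is a Schottky set $S$ such that $t\mapsto[F_t|S]$, where $F_t=\id+u_t$, is a homeomorphism of $T'$ onto $\Def(S)$. The set $S$ has the additional properties listed in Theorem~\ref{T:main}.
\end{proposition}

\begin{proof}
Choose continuous functions $\psi_k\colon T\to(-r_0,r_0)$ that vanish at $o$ and separate the points of $T$. Let $O_1,O_2,\dots$ be a base of non-empty open sets for $\Sph^n$. Put
$$r_k=\max\{r_{k-1},\,1-(1-r_0)q_k\}.$$
Starting from $(u^0,\{U_0\})$ we construct frames $(u^k,\cU_k)$, where $u^k$ is admissible for $r_k$. Each is a $2^{-k}\eps$-refinement of the previous one.

At stage $k$ we use $r=r_k$ and $K=k$. By Lemmas~\ref{L:PL} and~\ref{L:implant} we create two small disjoint balls in $W$ with the admissible gradients $\psi_kI$ and $(q_k-1)e_1\otimes e_1$. We place them in $O_k$ if $O_k$ meets $W$. A smaller ball $V_k$ inside the first one becomes a body. In the second one we pick three points $x_k$, $x_k+h_ke_1$, $x_k+h_ke_2$ and put them into bodies by Lemma~\ref{L:rod}. Then we apply Proposition~\ref{P:key}. With all changes small enough, we get a frame $(u^k,\cU_k)$ with the following property.
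\begin{itemize}
\item[$(*)$] Every $k$-quasiconformal homeomorphism that is the identity on $U_0$ and M\"obius on each body in $\cU_k$ is within $1/k$ of $\id+u^k_t$ for some $t\in T$.
\end{itemize}

The fields $u^k$ converge uniformly to a field $u$ that satisfies \eqref{E:lip}. The maps $u_t$ are $1$-Lipschitz and vanish outside $Q$, so $t\mapsto F_t$ is continuous in the uniform topology. Let $\cU=\bigcup_k\cU_k$. Each $O_k$ meets a body, so the union of the bodies is dense. The field on a body is never changed at later stages. Hence each $F_t$ is a similarity on each body, it is a homothety of ratio $1+\psi_k(t)$ on $V_k$, and
$$\frac{|F_t(x_k+h_ke_1)-F_t(x_k)|}{|F_t(x_k+h_ke_2)-F_t(x_k)|}=q_k(t).$$
If $t\notin T'$, this shows that $F_t$ is not quasisymmetric, and so not quasiconformal. If $t\in T'$, then $F_t$ is bi-Lipschitz by \eqref{E:lip}.

Let $G$ be any quasiconformal homeomorphism that is the identity on $U_0$ and M\"obius on every body. Then $(*)$ applies for all large $k$. By compactness of $T$ we get $G=F_t$ for some $t$, and necessarily $t\in T'$.

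Apply Proposition~\ref{P:fill} to the bodies in $\cU$. The resulting set $S$ has empty interior and satisfies $\delta\ge1/2$. By part (i) of that proposition and what we just proved, $t\mapsto[F_t|S]$ is a continuous map of $T'$ onto $\Def(S)$.

Suppose that $g_j\circ F_{t_j}\to F_t$ uniformly on $S$ for M\"obius transformations $g_j$. Then $g_j\to\id$ on $S\cap U_0$. This set is not contained in an $(n-1)$-sphere, so $g_j\to\id$ on $\Sph^n$. Thus $F_{t_j}\to F_t$ on $S\cap V_k$, and $\psi_k(t_j)\to\psi_k(t)$ for every $k$. Since $T$ is compact, $t_j\to t$. So our map is injective and has a continuous inverse.

Finally, by Proposition~\ref{P:fill}(ii) a quasisymmetric map of $S$ onto itself is the restriction of some $F_t$ that preserves a union of two balls in each $V_k$. Then $\psi_k(t)=0$ for all $k$. Hence $t=o$ and $F_t=\id$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
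Necessity follows from Lemma~\ref{L:nec}. Conversely, let $T'$ be a non-empty metrizable space that is a union of non-empty compact sets $T_1,T_2,\dots$. It is separable, so it embeds in the Hilbert cube. Let $T$ be its closure there, pick $o\in T_1$, and define
$$q_k(t)=\max\Big\{2^{-k},\ \max_{m\le k}2^{1-m}\big(1-k\dist(t,T_m)\big)\Big\}.$$
Then $0<q_k\le1$ and $q_k(o)=1$. If $t\in T_m$, then $q_k(t)\ge2^{1-m}$ for all $k$. If $t\notin T'$, then $q_k(t)\to0$. Now apply Proposition~\ref{P:final} with $u^0=0$ and $r_0=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:approx}]
Apply Proposition~\ref{P:final} with $T=\cF$, $o=\id$, $u^0_F=F-\id$, $r_0=r+\eps$, and $q_k\equiv1$.
\end{proof}

\section{Convex sets and Schottky groups}\label{s:hyp}

\begin{proof}[Proof of Theorem~\ref{T:hyp}]
(i) The members of $\mathcal C_{n+1}$ are the convex hulls of the Schottky sets in $\Sph^n$. Two of them are related by an isometry of $\Hy^{n+1}$ exactly when the Schottky sets are M\"obius equivalent. A quasi-isometry between them induces a quasisymmetric map between the Schottky sets \cite[Prop.~9.1]{BKM}. Conversely, a deformation extends to a quasiconformal map of $\Sph^n$, and hence to a quasi-isometry of $\Hy^{n+1}$. This quasi-isometry takes one hull to a set at finite Hausdorff distance from the other (see the proof of \cite[Thm.~9.4]{BKM}; this step does not depend on the dimension). So (i) follows from Corollary~\ref{C:k}.

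(ii) Let $T'$ be the given space, and let $S$ and $F_t$ be as in the proof of Theorem~\ref{T:main}. The reflections in the boundaries of the complementary balls of $S$ generate a discrete group $\Gamma_S$ \cite[Prop.~3.1]{BKM}. By \cite[Prop.~5.5]{BKM} every deformation $f$ of $S$ has a quasiconformal extension that conjugates the reflection in each sphere $\partial B$ to the reflection in $f(\partial B)$. For $f=F_t|S$ this gives a homomorphism $\rho_t$ on $\Gamma_S$ that depends continuously on $t\in T'$.

Conversely, suppose a quasiconformal map $F$ conjugates $\Gamma_S$ into the M\"obius group. The conjugate of a generator has a topological $(n-1)$-sphere as its fixed point set, and so it is a reflection. Hence $F|S$ is a deformation, and the homomorphism induced by $F$ is conjugate to some $\rho_t$.

It remains to show that $t_j\to t$ if $g_j\rho_{t_j}g_j^{-1}\to\rho_t$ for M\"obius transformations $g_j$. In this case $g_j(F_{t_j}(\partial B))\to F_t(\partial B)$ for each complementary ball $B$. We apply this to the special pairs in $U_0$ from the proof of Proposition~\ref{P:fill}. It shows that $g_j(p)\to p$ for each of their $n+2$ midpoints $p$, and so $g_j\to\id$. Applying it to a ball in $V_k$, we get $\psi_k(t_j)\to\psi_k(t)$ for all $k$. Hence $t_j\to t$.
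\end{proof}

\end{document}
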